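\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Poly}{Poly}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
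\newcommand{\fq}{\mathfrak q}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{Central zeros of Galois covers over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group with a nontrivial normal subgroup of odd order,
and let $\rho$ be a faithful irreducible representation of $G$. Fix a
nonsquare $q$, prime to $|G|$ and large in terms of $G$, and order the
geometrically connected $G$-covers of $\P^1_{\F_q}$ by their number of
branch points. We show that for $100\%$ of these covers, the Artin
$L$-function of $\rho$ has the least order of vanishing at $s=1/2$ that
its functional equation permits. Density one theorems of this kind were
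known for quadratic characters. Ours includes the characters of every
order $N$ that is not a power of $2$, as well as nonabelian families such
as $S_3$-covers and covers with any group of odd order. If $N$ is not a
prime power, it holds at every point $s$, so that almost no $N$-cyclic
Prym has a given isogeny factor. As an application, for every fixed
$q\equiv1\pmod 6$, the elliptic surfaces over $\P^1_{\F_q}$ with $j=0$,
ordered by conductor, have average rank $0$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper starts from the theorem of Rains \cite{Rains} that Pryms of
cyclic covers have large monodromy, and from its application to Selmer
groups of elliptic surfaces with $j=0$. Statistics obtained from monodromy
and Deligne's equidistribution theorem describe the limit $q\to\infty$,
whereas the heuristics they are meant to test concern a fixed global field.
So one is led to ask which of their predictions can be proved with $q$
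fixed. The most basic is the minimalist conjecture: in a family with large
monodromy, almost every $L$-function should have only those central zeros
that the functional equation forces. For $j=0$ and $q\equiv1\pmod6$, this
says that almost every curve has rank $0$.

The methods that control individual Selmer groups at fixed $q$ stop short
of this. The average size of the $\ell$-Selmer group bounds the proportion
of exceptions by about $1/\ell$, but homological stability computes that
average only when $q$ is large in terms of $\ell$. The resulting bound
tends to $0$ with $1/q$ and is positive for each $q$; see Ellenberg, Li and
Shusterman \cite{ELS}. For quadratic characters, density one was recently
proved by Koymans, Pagano and Shusterman \cite{KPS}, and Shen \cite{Shen}
extended their theorem to all global function fields of odd characteristic.
For other groups, the results we know of leave a positive proportion of the
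family undecided. David, Florea and Lal\'in \cite{DFL} prove that a positive
proportion of the central values are nonzero for power residue symbols of
higher order, and Ahlquist \cite{Ahlquist} obtains $77\%$ for a family of
$D_4$-quartic function fields.

It turns out that the cover need not be cyclic; what we use is an abelian
normal subgroup by which to twist it. Let $\rho$ be an irreducible
representation of a finite group $G$, and let $A$ be a minimal normal
subgroup of $G$ which is abelian of odd prime exponent $\ell$ and on which
$\rho$ is nontrivial. (If $\rho$ is faithful, then by the Feit--Thompson
theorem such an $A$ exists whenever $G$ has a nontrivial normal subgroup of
odd order.) Fix a sufficiently large nonsquare $q$ prime to $|G|$. Consider
the geometrically connected $G$-covers of $\P^1_{\F_q}$ with a prescribed
number of branch points in each conjugacy class, say $n$ in all, of which
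$r$ have inertia in $A$. Our main result, Theorem \ref{thm:main}, is that the
average number of central zeros of $L(s,\rho)$ not forced by the root number is
\[
O\bigl((\log n)^3(1+r)^{-\delta}\bigr)
\]
for some $\delta>0$. Averaged over all covers with at most $n$ branch
points, this is a negative power of $n$. If $\rho(Z(G))$ is not an
$\ell$-group, then $q$ may be a square and the central point may be replaced
by any other. This is the case for $j=0$, where we can also remove the
lower bound on $q$.

The proof has four parts. We first show that a typical cover has about
$\log r$ branch places with inertia in $A$ at which all the relevant local
cohomology vanishes. (These are ``silent'' in the sense of Mazur and Rubin
\cite{MR}.) Moving them independently gives a grid of covers with a common
quotient by $A$. Second, in the spirit of Poonen and Rains \cite{PR}, we
write the Selmer group of each cover in the grid as the intersection of a
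fixed Lagrangian with a varying one, and show that the latter is a
polynomial function of the moving places. Third, we show that its
distribution is nearly invariant under a congruence subgroup of a unitary
group over the group ring. This is our substitute at fixed $q$ for large
monodromy. Finally, an orthogonality argument shows that such a random
Lagrangian rarely has a large intersection with a fixed one.

Grids of twists, the congruences between their vertices, and the control of
the top difference by a nilpotent governing field are ideas of Smith
\cite{Smith}, and our argument owes its basic shape to that work. Smith
twists a fixed Galois module by characters. Here the twists are by cocycles
valued in a possibly noncentral subgroup, and the cover being twisted has
conductor as large as that of the twist. To obtain the necessary
uniformity, we deform all Selmer classes at once and use box norms
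\cite{Gowers}. As a result, we never need the distribution of the residual
Selmer group, only that its dimension is usually $O(\log n)$. This follows
from the homological stability theorem of Landesman and Levy \cite{LL},
applied to finitely many groups, which is why a single lower bound on $q$
suffices.

Section 2 fixes notation and proves the bound on residual Selmer groups,
and Section 3 constructs the grids. Section 4 introduces the Lagrangians,
Section 5 proves their equidistribution, and Section 6 deduces the main
theorem. Section 7 gives the applications and lists the cases that remain
open.

\section{Counting covers}

Let $G$, $A$, $\ell$ and $\rho$ be as above, and let $V$ be the space of
$\rho$; note that $V^A=0$. Let $q$ be prime to $|G|$, and let $K$ be the
function field of $\P^1_{\F_q}$. We write $G_K$ for its absolute Galois
group, $G_S$ for the quotient unramified outside $S$, and $D_v\supset I_v$
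for fixed decomposition and inertia groups at $v$. The kernel of
$\deg:G_K\to\hat\Z$, or its intersection with a subgroup or image in a
quotient, is called the {\em geometric} subgroup. We fix a compatible system
of roots of unity, and thus generators of tame inertia. We use local and
Poitou--Tate duality as in \cite[Chapter I]{Milne}. Recall that for finite
modules of order prime to $q$, ramified or not, the unramified local classes
of a module and of its Cartier dual are exact annihilators.

A {\em cover} is a homomorphism $\phi:G_K\to G$ which is surjective on the
geometric subgroup. Its {\em type} $\bn$ records the number of geometric
branch points in each nontrivial conjugacy class. Let $\cH_\bn$ be the set of
covers of type $\bn$, let $n$ be the total number of geometric branch points,
and let $r$ be the number with inertia in $A$. If $X$ is the covering curve
and $F$ the geometric Frobenius, then the Artin $L$-function, in the variable
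$u=q^{-s}$, is
\[
\det\bigl(1-uF\mid (H^1(X_{\bar\F_q},\bar\Q_\ell)\otimes V)^G\bigr).
\]
Its inverse roots are $q$-Weil numbers of weight $1$. Fix such a number
$\alpha$ and let $\ord(\phi)$ be the order of vanishing at $u=1/\alpha$.
If $\rho$ is symplectic and $\alpha^2=q$, the parity of $\ord(\phi)$ is
determined by the sign of the functional equation, and we define the
{\em excess} to be $\exc(\phi)=2\lfloor\ord(\phi)/2\rfloor$. In all other
cases $\exc(\phi)=\ord(\phi)$.

Implied constants may depend on $G$, $q$ and $\alpha$. We assume throughout:
\begin{itemize}
\item[(H)] There are $z_0\in Z(G)$, an integer $d_0$ with
$q^{d_0}\equiv1\pmod\ell$, and an embedding $\bar\Q\to\bar\Q_\ell$ under
which the scalar $\rho(z_0)\alpha^{d_0}-1$ is a unit.
\end{itemize}

\begin{lem}\label{lem:H}
Hypothesis {\rm(H)} holds if $q$ is not a square and $\alpha^2=q$. It holds
for all $q$ and $\alpha$ if $\rho(Z(G))$ is not an $\ell$-group.
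\end{lem}

\begin{proof}
In the first case, take $z_0=1$ and let $d_0$ be the order of $q$ modulo
$\ell$. If $d_0$ is even, then $\alpha^{d_0}\equiv-1$. If it is odd, then
$\alpha^{d_0}$ is conjugate to its negative, so reduces to $-1$ under some
embedding. In the second case, take $d_0=0$ and $\rho(z_0)\ne1$ of order
prime to $\ell$.
\end{proof}

Let $e$ be the least common multiple of the orders of the multiplicative
groups of the residue fields of $\Z[\alpha]$ above $\ell$. Thus
$\ell-1\mid e$. Put
\[
\Gamma=G/A\times\Z/e\Z,\qquad z=(z_0,d_0)\in Z(\Gamma).
\]
For a cover $\phi$, let $\bar\phi$ be its reduction modulo $A$, and let
$L/K$ be the $\Gamma$-extension cut out by $(\bar\phi,\deg)$. If $S$ contains
the places ramified in $L$, let $L_S$ be the maximal elementary abelian
$\ell$-extension of $L$ unramified outside $S$. Taking $S$ to be the set of
branch places of $\phi$, define
\[
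s(\phi)=\dim\Gal(L_S/L)=\dim H^1(G_S,\F_\ell[\Gamma]).
\]
By restriction to $L$, we have $\dim H^1(G_S,M)\ll s(\phi)+1$ for any fixed
$\F_\ell[\Gamma]$-module $M$. The case $M=\mu_\ell$ gives $|S|\ll s(\phi)+1$.

Let $b$ be the number of orbits of the $q$-th power map on nontrivial
conjugacy classes. The type of a cover is constant on these orbits.

\begin{defn}
We call $q$ {\em good} if the following hold.
\begin{itemize}
\item[(G1)] $|\cH_\bn|\ll q^n$ for every type, and for large $n$ there are
$\gg n^{b-1}q^n$ covers with at most $n$ geometric branch points.
\item[(G2)] There is a constant $C_0$ such that in every nonempty $\cH_\bn$,
the proportion of covers with $s(\phi)>C_0\log n$ is $O(n^{-2})$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:large}
Every $q$ prime to $|G|$ and larger than a constant depending only on $G$
and $[\Q(\alpha):\Q]$ is good.
\end{prop}

\begin{proof}
Let $H$ be a finite group, and consider the Hurwitz space of connected
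$H$-covers of $\A^1$, pointed over a tangential base point at $\infty$, with
$n_j$ branch points in the $j$-th conjugacy class. By
\cite[Theorem 1.4.1]{LL}, there are constants $C',C''$ such that the $i$-th
homology of the complex Hurwitz space is unchanged on increasing any one
$n_j>C'i+C''$. A Hurwitz space with $n'$ branch points has total Betti number
at most $(2|H|)^{n'}$ \cite[Proposition 2.5]{EVW}. Thus its $i$-th Betti
number is at most $C_H^{i+1}$, uniformly in the $n_j$, and the same holds in
characteristic prime to $|H|$ \cite[Proposition 7.7]{EVW}. For $q$ large in
terms of $H$, the trace formula and Deligne's bounds now show that any
$\F_q$-form of this space has $O(q^{n'})$ points, and that each
Frobenius-stable geometric component has at least $q^{n'}/2$.

A homomorphism from $G_K$ to a finite group, with geometric image $H$, is
specified by the image $g$ of Frobenius at the tangential base point and a
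rational point on the twist of such a Hurwitz space by $g$. (Twisted Hurwitz
spaces are used in the same way in \cite{ELS}.) Since the monodromy at
$\infty$ is constant on components, every nonempty $\cH_\bn$ has size
$\asymp q^n$. A cover $\phi$ together with a cocycle in
$Z^1(G_S,\F_\ell[\Gamma])$ is a homomorphism to
$\F_\ell[\Gamma]\rtimes(G\times\Z/e\Z)$ whose geometric image has order prime
to $q$. Summing over the $n^{O(1)}$ possible types gives
$\sum_{\phi\in\cH_\bn}\ell^{s(\phi)}\ll n^{O(1)}q^n$, and (G2) follows.

Finally, the description of components and their Galois action by lifting
invariants (\cite{Wood}, \cite[\S12]{LWZB}) gives an integer $M$ with the
following property. For any type which is constant on orbits, and whose entries
are all sufficiently large multiples of $M$, some component parametrizing
covers unramified at $\infty$ is Frobenius-stable. There are $\gg n^{b-1}$
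such types with total between $n-O(1)$ and $n$. This proves (G1).
\end{proof}

\begin{prop}\label{prop:kummer}
Suppose that $G$ is cyclic of order $N\mid q-1$. Then $q$ is good if $N$ is
a power of $\ell$, or if $N=6$ and $e=2$.
\end{prop}

\begin{proof}
The covers are $y^N=c\prod_{0<i<N}f_i^i$, with the $f_i$ monic, squarefree
and coprime. The upper bound in (G1) is clear. The lower bound follows from
the pole of order $N-1$ of $\prod_v(1+(N-1)u^{\deg v})$ at $u=1/q$.
Taking the nonconstant $f_i$ irreducible shows that a nonempty $\cH_\bn$ has
at least $n^{-O(1)}q^n$ elements, and counting factorizations gives
$\sum_\phi2^{|S|}\ll n^{O(1)}q^n$. In proving (G2), we may therefore restrict
to covers with $|S|\ll\log n$. If $N$ is a power of $\ell$, the composition
factors of $\F_\ell[\Gamma]$ are geometrically constant, so
$s(\phi)\ll|S|+1$.

If $N=6$ and $e=2$, let $J$ be the Jacobian of the intermediate double cover
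and $J'$ its constant quadratic twist. Then
$s(\phi)\le\dim J(\F_q)[3]+\dim J'(\F_q)[3]+O(|S|+1)$. By \cite{DW}, there are
$O(q^{n'})$ cubic extensions of $K$ with discriminant of degree $n'$. By class
field theory, the sum of $|J(\F_q)[3]|$ over double covers with $n'$ branch
points is thus $O(q^{n'})$. Each double cover lies under at most
$n^{O(1)}q^{n-n'}$ of our covers. So the sums of $|J(\F_q)[3]|$ and
$|J'(\F_q)[3]|$ over our covers are at most $n^{O(1)}q^n$, giving (G2).
\end{proof}

\section{Moving the branch points}

Fix a small constant $\kappa>0$. Until the proof of Theorem \ref{thm:main},
we assume that $r$ is large and that $\log n\le r^\kappa$. Put
\[
m_0=\ell e\lceil\kappa\log r\rceil,\qquad k=\lfloor m_0/|A|\rfloor.
\]
We will move $m_0$ places and work modulo $\ell^k$. Note that $2^{m_0}$ and
$\ell^k$ are at most $r^{O(\kappa)}$.

By a {\em pointed place} we mean a place $\fp$ of $L$ unramified over $K$.
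It has a Frobenius element in $\Gamma$, and its {\em degree} will mean the
degree of the place of $K$ below it. We use the Chebotarev theorem in the
following form, which is a consequence of the Riemann hypothesis for curves.
Let $\gamma\in\Gamma$, and let $d\ge r^{1/4}$ be congruent to its second
coordinate. Then there are $\asymp q^d/d$ pointed places with degree $d$ and
Frobenius $\gamma$. Let $M\supset L$ be a tame Galois extension of $K$ with
$n^{O(1)}$ geometric branch points. Let $\theta$ be a function bounded by $1$
on the preimage of $\gamma$ in $\Gal(M/K)$, invariant under conjugation by
$\Gal(M/L)$. Then the average of $\theta(\Fr_\fp)$ over these places differs
from the average of $\theta$ over the appropriate coset of the geometric
subgroup of $\Gal(M/L)$ by
\begin{equation}\label{eq:cheb}
O\bigl((n[M:K])^{O(1)}q^{-d/3}\bigr).
\end{equation}

The lifts of $\bar\phi$ to $G$ form a torsor under $Z^1(G_K,A)$, by
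$\phi\mapsto c\phi$. If the class of $c$ is unramified at $v$, then $c\phi$
and $\phi$ are conjugate on $I_v$. The {\em residue} of $c$ is its image in
$\bigoplus_vH^1(K_v,A)/H^1_{\rm ur}(K_v,A)$. At a place unramified in $L$,
both cocycles and lifts restrict to homomorphisms from inertia to $A$. We
write $x[\fp]$ for the residue taking the inertia generator at $\fp$ to $x$.
It exists when $\Fr_\fp$ takes $x$ to its $q^{\deg\fp}$-th power, so for every
$x$ when $\Fr_\fp=z$. If $x\ne1$, a lift with this residue is a cover, since
$A$ is minimal normal. The place then contributes $\deg\fp$ branch points
to the type, spread evenly over the orbit of the class of $x$.

Let $A^D=\Hom(A,\mu_\ell)$, a simple module. Let $\cS\subset H^1(K,A^D)$ be
the group of everywhere unramified classes, and let $\cS_0$ consist of those
inflated from $G/A\times\hat\Z$. Local duality associates to $x[\fp]$ the
functional
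\[
\lambda(x[\fp]):\chi\mapsto\chi(\Fr_\fp)(x)
\]
on $\cS$, up to a fixed sign. By Poitou--Tate duality, a sum of local residues
is the residue of a global cocycle precisely when the functionals add to $0$.
The number $Z$ of such cocycles then depends only on $\bar\phi$.

\begin{lem}\label{lem:functional}
Suppose $s(\phi)\ll\log n$ and $x\ne1$. Let $\fp$ range over the pointed places
of degree $d\ge r^{1/4}$ with a given Frobenius $\gamma$ for which $x[\fp]$
exists. The restriction of $\lambda(x[\fp])$ to $\cS_0$ depends only on $x$,
$\gamma$ and $d\bmod\ell e$. Each functional with that restriction occurs
$\asymp q^d/(d\,|\cS/\cS_0|)$ times.
\end{lem}

\begin{proof}
A cocycle on $G/A\times\hat\Z$ factors through $G/A\times\Z/\ell e\Z$, which
gives the first claim. A class outside $\cS_0$ restricts to a nonzero
equivariant homomorphism from the geometric subgroup of $G_L$ to $A^D$, and
this must be surjective. As $|\cS|\le n^{O(1)}$, the second claim follows
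from \eqref{eq:cheb} and Fourier inversion.
\end{proof}

Call a branch place of $\phi$ {\em free} if it has inertia in $A$, Frobenius
$z$ in $\Gamma$, and degree between $r^{1/4}$ and $r^{1/2}$.

\begin{prop}\label{prop:free}
The covers with $s(\phi)\le C_0\log n$ whose free places have fewer than
$m_0$ distinct degrees form a proportion $O(2^{-m_0}\log n)$ of $\cH_\bn$.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of these covers. Each has $O(\log n)$ branch
places, so we may choose one with inertia in $A$ and degree $d\ge r^{3/4}$,
say with residue $x[\fp]$. Declare $\phi,\phi'\in\mathcal B$ equivalent if they
have the same $\bar\phi$, $d$, $x$ and $\Fr_\fp$, and differ by a cocycle with
residue $x[\fp']-x[\fp]$. By Lemma \ref{lem:functional}, the class of $\phi$ has
$O(W)$ elements, where $W=Zq^d/(d\,|\cS/\cS_0|)$.

Take a representative $\phi$. Choose pointed places $\fp_1,\dots,\fp_{m_0}$
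with Frobenius $z$ and degrees $d_i\equiv d_0\pmod{\ell e}$ in
$[r^{1/4},r^{1/2}]$. We require the $d_i$ to differ from each other and from
the degrees of the branch places of $\phi$. Since $\ell e\mid m_0$, the sum
$\sum d_i$ is divisible by $\ell e$, and $\sum\lambda(x[\fp_i])$ vanishes on
$\cS_0$. By the lemma, there are $\gg Wq^{-\sum d_i}$ ways to choose a pointed
place $\fp''$, outside the branch locus, with degree $d-\sum d_i$ and
Frobenius $\Fr_\fp$, together with a cocycle $c$ with residue
\[
x[\fp'']-x[\fp]+\sum_ix[\fp_i].
\]
The cover $c\phi$ again has type $\bn$. Summing over the $\fp_i$, we obtain
$\gg W(c_1\log r)^{m_0}$ tuples $(c\phi,\fp'',\fp_1,\dots,\fp_{m_0})$, where
$c_1>0$ is independent of $\kappa$.

Such a tuple determines the class of $\phi$. Given $c\phi$, there are
$O(\log n)$ choices of $\fp''$. Its free places have fewer than $2m_0$ distinct
degrees, and $d_i$ determines the place below $\fp_i$, so there are at most
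$(2m_0|\Gamma|)^{m_0}$ choices of the $\fp_i$. Therefore
\[
|\mathcal B|\,(c_1\log r)^{m_0}\ll(\log n)(2m_0|\Gamma|)^{m_0}|\cH_\bn|,
\]
which suffices when $\kappa$ is small.
\end{proof}

A {\em marking} of a cover $\phi$ is a tuple $o=(o_1,\dots,o_{m_0})$ of pointed
places over free places of distinct degrees $d_i$. Let $x_i[o_i]$ be the
residues, and let $S$ be the set of the remaining branch places. Let $\cP_i$ be
the set of pointed places outside $S$ with degree $d_i$ and Frobenius $z$, and let
$\Omega_i\subset\cP_i$ consist of those with
$\lambda(x_i[\fp])=\lambda(x_i[o_i])$. For $\fp\in\Omega_i$, choose a cocycle
$c_\fp$ with residue $x_i[\fp]-x_i[o_i]$, taking $c_{o_i}=1$. We obtain a
{\em grid} of marked covers
\[
\phi_f=c_{f_1}\cdots c_{f_{m_0}}\phi\in\cH_\bn,\qquad
f\in\Omega=\Omega_1\times\cdots\times\Omega_{m_0}.
\]
Outside $S$, the residue of $\phi_f$ is $\sum_ix_i[f_i]$. Any point of $\Omega$
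can serve as the base point $o$.

The twists of this grid by the $Z$ everywhere unramified cocycles are
disjoint, and their union is independent of the choices of $c_\fp$ and base
point. These unions partition the marked covers, and the number of markings of
a cover is constant on each. Thus the uniform measure on the covers that admit
a marking is a convex combination of uniform measures on grids. We will only
need grids containing a cover with $s(\phi)\le C_0\log n$, and we assume this
from now on. Then $|\Omega_i|\ge n^{-O(1)}|\cP_i|$ by Lemma \ref{lem:functional}.

To compare the cohomology of different covers in a grid, we need some auxiliary
places. Let $\cP$ be the set of places of $K$ below the $\cP_i$, and write
$\Z_\ell[\alpha]=\Z_\ell\otimes\Z[\alpha]$.

\begin{defn}
A {\em prepared} grid is obtained from a grid by shrinking the $\Omega_i$,
enlarging $S$, and choosing a set $\Sigma$ of $h$ places, in such a way that
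$S$, $\Sigma$ and $\cP$ are disjoint and the following hold.
\begin{itemize}
\item[(P1)] $|S|+h\ll\log n$, the places in $S\cup\Sigma$ have degree
$n^{O(1)}$, and $|\Omega_i|\ge n^{-O(1)}|\cP_i|$.
\item[(P2)] The $\phi_f$ all agree on $D_v$ for $v\in S$. For $v\in\Sigma$ they
are trivial on $D_v$, and $\alpha^{\deg v}\equiv1$ modulo $\ell^k\Z_\ell[\alpha]$.
\item[(P3)] The Frobenius elements above $\Sigma$ generate the geometric
subgroup of $\Gal(L_S/L)$.
\item[(P4)] A class in $H^1(G_S,A)$ which is locally trivial on $S$ is locally
trivial everywhere.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:prepare}
If a set of covers has density at most $\epsilon$ in every prepared grid, then
it has density $O(\epsilon+1/n)$ in every grid.
\end{lem}

\begin{proof}
The classes considered in (P4) form a space of dimension $O(\log n)$. If one of
them is nontrivial at some place, then by Chebotarev it is nontrivial at a place
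of degree between $n$ and $2n$. Adding that place to $S$ shrinks the space. So
(P4) holds after $O(\log n)$ additions. The geometric subgroup of $\Gal(L_S/L)$
then has generators $\sigma_1,\dots,\sigma_h$ with $h\ll\log n$.

Choose $D\in(2n,3n]$ divisible by $\ell e$ and by the order of $\alpha$ modulo
$\ell^k$. For each $j$ independently, choose a random pointed place of degree
$jD$ with Frobenius $\sigma_j$, and let $\Sigma$ be the set of places below.
Say that $f$ {\em splits} if $\phi_f$ is trivial at $\Sigma$. The $A$-extension
of $L$ cut out by $\phi_f$ is geometrically disjoint from $L_S$, since inertia
groups outside $S$ generate $A$. By \eqref{eq:cheb}, each $f$ therefore splits
with probability $(1+o(1))|A|^{-h}$, uniformly in $f$.

For each $\Sigma$, partition $\Omega_i$ by the restrictions of $c_\fp$ to the
$D_v$, $v\in S\cup\Sigma$. There are at most $|A|^{2|S|+2h}\le n^{O(1)}$ parts.
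Discard the parts of relative size below $n^{-C}$, with $C$ so large that the
density lost in $\Omega$ is at most $|A|^{-h}/n$. In a product of the remaining
parts, either no point splits, or all do and the product is a prepared grid.
Hence the density of points that split and lie in the given set is at most
$\epsilon$ times the density of points that split, plus $|A|^{-h}/n$. Now
average over $\Sigma$.
\end{proof}

\section{Selmer groups and Lagrangians}

Fix a prepared grid, and put $S'=S\cup\Sigma\cup\cP$.

The ring $\Z_\ell[\alpha][G]$ has an involution with $g^*=g^{-1}$ and
$\alpha^*=q/\alpha$. Let $R$ be its largest direct factor in which the central
element $\alpha^{d_0}z_0-1$ is invertible. Since
$(\alpha^{d_0}z_0)^*\equiv(\alpha^{d_0}z_0)^{-1}\pmod\ell$, the involution
preserves $R$. By (H), $V$ is a module over $R\otimes\bar\Q_\ell$. As
$\Z_\ell[\alpha]$ is monogenic, there is a linear form $\tr:R\to\Z_\ell$ for
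which $\tr(yy')$ is a perfect pairing. In particular, $R_k=R/\ell^kR$ is
self-injective. Let $\fa$ be the two-sided ideal of $R$, or of $R_k$, generated
by the $x-1$ with $x\in A$. Since $\fa^{|A|}\subset\ell R$, we have
$\fa^{m_0}=0$ in $R_k$.

For a left $R$-module $T$, let $T_f$ be the Galois module on which $\sigma$ acts
by $\tilde\phi_f(\sigma)=\alpha^{\deg\sigma}\phi_f(\sigma)$. These elements
generate $R$ as a $\Z_\ell$-algebra, and satisfy
$\tilde\phi_f(\sigma)^*\tilde\phi_f(\sigma)=q^{\deg\sigma}$. On a simple
$R$-module the action factors through $\Gamma$, is independent of $f$, and
makes $z-1$ invertible. Call a finite $(\Z/\ell^k\Z)[G_{S'}]$-module
{\em admissible} if its composition factors are simple $R$-modules and $D_v$
acts trivially for $v\in\Sigma$. This class is closed under subquotients and
Cartier duality.

For $v\in\Sigma$, the maximal abelian quotient of $D_v$ of exponent $\ell^k$ is
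free over $\Z/\ell^k\Z$ on a Frobenius element and an inertia generator. For admissible $M$,
evaluation at these elements gives a map
\[
\loc:H^1(G_{S'},M)\to\bigoplus_{v\in\Sigma}H^1(K_v,M)=M^{2h}.
\]
We write elements of the target as columns $w=(w^+;w^-)$, where $w^-$ consists of the
values on inertia. We scale the generators so that for any equivariant pairing $B$
into $\mu_{\ell^k}\cong\Z/\ell^k\Z$, the sum of the local cup products is
\[
[w,w']_B=\sum_{v\in\Sigma}\bigl(B(w_v^+,w_v'^-)-B(w_v^-,w_v'^+)\bigr).
\]

\begin{lem}\label{lem:adm}
Let $M$ be admissible.
\begin{itemize}
\item[(a)] $H^0(K,M)=0$, and $H^i(K_v,M)=0$ for all $i$ and all $v\in\cP$.
\item[(b)] The map $\loc$ is injective.
\item[(c)] The map $H^1(G_{S'},M)\to\bigoplus_{v\in S}H^1(K_v,M)$ is surjective,
and the map $H^2(G_{S'},M)\to\bigoplus_{v\in S\cup\Sigma}H^2(K_v,M)$ is injective.
\end{itemize}
\end{lem}

\begin{proof}
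For (a), we may take $M$ simple. Then $z$ has no fixed vectors in $M$ or its
dual, and we apply local duality and the local Euler characteristic formula.
Part (b) also reduces to simple $M$, since $M\mapsto M^{2h}$ is exact. A class in
the kernel is unramified outside $S$ by (a), so is inflated from
$G/A\times\hat\Z$ by (P3). This group has a central element acting without fixed
vectors, so its cohomology vanishes. Part (c) follows by Poitou--Tate duality
from (a) and from (b) for the dual of $M$.
\end{proof}

Give $R_k^{2h}$ the skew-Hermitian form
\[
\langle w,w'\rangle=(w^+)^*w'^--(w^-)^*w'^+,
\]
where $*$ includes transposition. A {\em Lagrangian} is a right submodule equal
to its own orthogonal complement. Let $\Lambda_f\subset R_k^{2h}$ be the image
under $\loc$ of the classes in $H^1(G_{S'},(R_k)_f)$ that are unramified on $S$.
The pairing $\tr(y^*y')$ makes $(R_k)_f$ self-dual, so $\Lambda_f$ is a Lagrangian
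by Poitou--Tate duality. Its intersection with $R_k^h\oplus0$ is the Selmer group
of everywhere unramified classes.

Let $T$ be a finite left $R_k$-module. Any function $u:\Omega\to T$ is uniquely a
sum $\sum_Ju_J$ over $J\subset\{1,\dots,m_0\}$, where $u_J$ depends only on the
coordinates in $J$ and vanishes when one of them is at the base point. Let
$\Poly(\Omega,T)$ consist of the functions for which each $u_J$ takes values in
$\fa^{|J|}T$. The identity
\[
\tilde\phi_f(\sigma)=\sum_J\prod_{i\in J}(c_{f_i}(\sigma)-1)\cdot\tilde\phi_o(\sigma)
\]
shows that this is a Galois submodule of $\bigoplus_fT_f$. It is thus admissible.

Let $\cG_m=1+\Mat_{2h}(\fa^m)\subset\mathrm{GL}_{2h}(R_k)$ for $m\ge1$, and let
$\cU_m$ be its unitary subgroup.

\begin{prop}\label{prop:poly}
There are a finite left $R_k$-module $T$, a cocycle $(a_f)_f$ on $G_{S'}$ with
values in $\Poly(\Omega,T)$, and matrices
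\[
g_f=1+\sum_{J\ne\emptyset}X_J(f)\in\cG_1,\qquad X_J(f)\in\Mat_{2h}(\fa^{|J|}),
\]
with components $X_J$ as above, which have the following properties. The entries of
$w=\loc a_o$ generate $T$; every element of $\Lambda_o$ is $\pi(w)$ for some
$R$-linear $\pi:T\to R_k$; and
\[
\loc a_f=g_fw,\qquad \Lambda_f=g_f\Lambda_o.
\]
\end{prop}

\begin{proof}
Combine all the classes defining $\Lambda_o$ into a single class with values in
a power of $R_k$. Let $T$ be the submodule generated by the entries of its
localization $w$. By Lemma \ref{lem:adm}(b), the class vanishes modulo $T$, so it
is represented by a cocycle $a_o$ with values in $T_o$.

Evaluation at $o$ is a surjection $\Poly(\Omega,T)\to T_o$ with admissible kernel.
By (P2), the constant functions split it over $D_v$ for $v\in S\cup\Sigma$. By
Lemma \ref{lem:adm}(c), $a_o$ therefore lifts to a cocycle $(a_f)$, and we may
choose the lift so that on each $D_v$ with $v\in S$ it is cohomologous to the
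constant lift. The $J$-component of $\loc a_f$ has entries in $\fa^{|J|}T$, so is
of the form $X_J(f)w$. If $\pi$ is a coordinate projection, then $\pi(a_f)$ is
unramified on $S$ and has localization $g_f\pi(w)$. Thus
$g_f\Lambda_o\subset\Lambda_f$, and both have $|R_k|^h$ elements.
\end{proof}

We will need to know that these cocycles take many values. Let $G^\circ$ be the
intersection of the geometric subgroup of $G_K$ with the kernels of all the $\phi_f$.

\begin{lem}\label{lem:onto}
For every $f$, we have $a_f(G^\circ)=T$.
\end{lem}

\begin{proof}
On $G^\circ$, the cocycle is an equivariant homomorphism, so its image $T'$ is an
$R$-submodule. Modulo $T'$, it is inflated from $G_K/G^\circ$. If $\sigma\in G_K$
maps to $z$, then all the covers in the grid take $\sigma^\ell$ to $z_0^\ell$. So
$\sigma^\ell$ is central in $G_K/G^\circ$, and $\sigma^\ell-1$ is invertible on
$(T/T')_f$. Hence $a_f$ is a coboundary modulo $T'$. The entries of $g_fw$ thus
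lie in $T'$, and they generate $T$.
\end{proof}

\section{Equidistribution}

We write $\E$ for an average and $\be(y)=\exp(2\pi\sqrt{-1}\,y/\ell^k)$. The goal
of this section is the following.

\begin{thm}\label{thm:equi}
For any prepared grid and any function $\Phi$ on Lagrangians with $|\Phi|\le1$,
\[
\E_{f\in\Omega}\Phi(\Lambda_f)=\E_{f\in\Omega}\E_{u\in\cU_2}\Phi(u\Lambda_f)+O(1/r).
\]
\end{thm}

\subsection{Reduction to a character sum}

Two Lagrangians in the same $\cG_m$-orbit are in the same $\cU_m$-orbit. Indeed,
let $g\mapsto g^\vee$ be the inverse of the adjoint, an automorphism of order $2$
of $\cG_m$. If $\Lambda$ and $g\Lambda$ are Lagrangian, then
$g^\vee\Lambda=g\Lambda$. So $y=g^{-1}g^\vee$ stabilizes $\Lambda$ and satisfies
$y^\vee=y^{-1}$. As $y$ has odd order, some power $y^{1/2}$ is a square root of
$y$, and $gy^{1/2}$ is unitary.

Thus a $\cU_{m+1}$-invariant function on the Lagrangians in $\cG_1\Lambda_o$
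extends to a $\cG_{m+1}$-invariant function on that orbit. Since
$\cU_{m_0+1}=1$, it suffices to compare the averages over $\cU_{m+1}$ and $\cU_m$
for $2\le m\le m_0$. Decompose the extended function under the abelian group
$\cG_m/\cG_{m+1}\cong\Mat_{2h}(\fa^m/\fa^{m+1})$. The components $\Phi_\eta$ are
bounded by $1$ and satisfy
\[
\Phi_\eta((1+X)\Lambda)=\be(\eta(X))\Phi_\eta(\Lambda),\qquad X\in\Mat_{2h}(\fa^m).
\]
There are at most $\exp(r^{O(\kappa)})$ of them, and those with $\eta$ trivial on
$\cU_m$ are unchanged by averaging. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\E_f\Phi_\eta(\Lambda_f)\ll\exp(-r^{1/8})
\end{equation}
when $\Phi_\eta\ne0$ and $\eta$ is nontrivial on $\cU_m$. We do this with the
coordinates after the $m$-th held fixed. Choose the base point in the resulting
slice, and ignore those coordinates from now on. Write $[m]=\{1,\dots,m\}$.

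\begin{lem}\label{lem:B}
There is a bilinear form $B:T\times T\to\Z/\ell^k\Z$ such that
\[
B(yu,u')=B(u,y^*u')\quad(y\in R),\qquad B(\fa^{m+1}T,T)=0,\qquad \eta(X)=[Xw,w]_B.
\]
Its symmetrization $B^+(u,u')=B(u,u')+B(u',u)$ is nonzero on $\fa^mT\times T$.
\end{lem}

\begin{proof}
The group $\cG_m/\cG_{m+1}$ is central in $\cG_1/\cG_{m+1}$. Since
$\Phi_\eta\ne0$, it follows that $\eta(X)=0$ whenever
$X\Lambda_o\subset\Lambda_o$. The latter condition says that
$\tr\langle Xw',w''\rangle=0$ for all $w',w''\in\Lambda_o$. So $\eta$ is a sum of
such functionals, say $\eta(X)=\sum_j\tr\langle X\pi_j(w),\pi'_j(w)\rangle$. Put
$B(u,u')=\sum_j\tr(\pi_j(u)^*\pi'_j(u'))$. The first and third identities are
immediate. For the second, apply $\eta$ to matrices with a single nonzero entry,
lying in $\fa^{m+1}$, and recall that the entries of $w$ generate $T$.

By the first identity, unitary matrices preserve $[\ ,\ ]_B$. For $1+X\in\cU_m$
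this gives $[Xw,w]_B+[w,Xw]_B=0$. If $B^+$ vanished on $\fa^mT\times T$, the two
terms would be equal, and $\eta$ would be trivial on $\cU_m$.
\end{proof}

Note that $B$ is an equivariant pairing $T_f\times T_f\to\mu_{\ell^k}$ for every
$f$. Write $f=(\bp,\fq)$, with $\bp=(\fp_1,\dots,\fp_{m-1})$. For
$J\subset[m-1]$, let $\bp_J$ be obtained from $\bp$ by moving the coordinates outside
$J$ to the base point. Define
\[
\Theta(\bp,\fq)=\sum_{J\subset[m-1]}(-1)^{m-1-|J|}
\bigl[\loc a_{\bp_J,\fq}-\loc a_{\bp_J,o_m},\ \loc a_{\bp_J,o_m}\bigr]_B.
\]
With $X_\emptyset=1$, inclusion--exclusion gives
$\Theta=\sum_{J_1\cup J_2=[m-1]}[X_{J_1\cup\{m\}}w,X_{J_2}w]_B$. The terms with
$J_1=[m-1]$ and $J_2\ne\emptyset$ vanish by Lemma \ref{lem:B}. So
$\Theta-\eta(X_{[m]})$ depends only on the $X_J$ with $J\ne[m]$. We also have
$\Phi_\eta(\Lambda_f)=\be(\eta(X_{[m]}))\Phi_\eta((g_f-X_{[m]})\Lambda_o)$. Thus
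\begin{equation}\label{eq:lower}
\Phi_\eta(\Lambda_f)=\be(\Theta(f))\,\Psi\bigl((X_J(f))_{J\ne[m]}\bigr)
\end{equation}
for some function $\Psi$ bounded by $1$.

\subsection{Reciprocity}

We next show that $\Theta$ depends on $\fq$ essentially through a Frobenius element.

Let $T_\bp$ be the module of polynomial functions $J\mapsto u(J)\in T$ on the cube
of subsets of $[m-1]$, with base point $\emptyset$. Here $G_K$ acts at the vertex
$J$ through $\tilde\phi_{\bp_J,o_m}$. Let $T_\bp^i$ be the submodule whose
$J$-components lie in $\fa^{|J|+i}T$. The equivariant pairing
\[
\mathbf B(u,u')=\sum_J(-1)^{m-1-|J|}B(u(J),u'(J))
=\sum_{J_1\cup J_2=[m-1]}B(u_{J_1},u'_{J_2})
\]
vanishes on $T^i_\bp\times T^j_\bp$ for $i+j\ge2$. The map $(x,u)\mapsto(x-1)u$ is an
equivariant bilinear map $A\times T_\bp\to T^1_\bp/T^2_\bp$. We may therefore define
an equivariant pairing
\[
\beta:T_\bp\times T_\bp\to A^D,\qquad\beta(u,u')(x)=\mathbf B((x-1)u,u').
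\]
All cup products below are taken with respect to these pairings.

The tuple $a=(a_{\bp_J,o_m})_J$ is a cocycle with values in $T_\bp$, and
$y=(a_{\bp_J,\fq}-a_{\bp_J,o_m})_J$ is a cochain with values in $T^1_\bp$. Since $a+y$
is a cocycle for the action twisted by $c_\fq$, we have
\begin{equation}\label{eq:dy}
dy\equiv-c_\fq\cup a\pmod{T^2_\bp}.
\end{equation}
The class of $a\cup a$ in $H^2(K,A^D)$ is locally trivial outside $S\cup\Sigma$, by
Lemma \ref{lem:adm}(a) on $\cP$ and because $a$ is unramified elsewhere. The
group of everywhere locally trivial classes is dual to a subgroup of $H^1(G/A,A)$.
Hence only $n^{O(1)}$ classes occur as $\bp$ varies. For each, choose one
{\em reference} tuple, and let $\bp^\flat$ be the reference tuple for the class of $\bp$.

Now replace $T_\bp$ by $\hat T_\bp=T_\bp\oplus T_{\bp^\flat}$, with the pairing
$\mathbf B\oplus(-\mathbf B)$. We keep the names $a$, $y$ and $\beta$ for the
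resulting objects. Then $a\cup a=d\psi$ for a continuous cochain $\psi:G_K\to A^D$.
For $v\in\cP$, there is a unique $t_v\in\hat T_\bp$ with $a=dt_v$ on $D_v$, and
\[
\psi_v=\psi-t_v\cup a
\]
is a local cocycle. For $v\notin S'$, we obtain a local cocycle by subtracting
from $\psi$ an unramified primitive of $a\cup a$. Almost all of these local
cocycles are unramified. By (P4) and Poitou--Tate duality, any finite set of
residues outside $S\cup\Sigma$ is realized by a class in $H^1(K,A^D)$ with no
other ramification outside $S\cup\Sigma$. We may therefore choose $\psi$ so that
all the local cocycles are unramified. This choice depends only on $\bp$.

For any $\fq\in\cP_m$, lying over $v$, let $\theta_\bp(\fq)$ be the local pairing of
$x_m[\fq]$ with $\psi_v$.

\begin{lem}\label{lem:recip}
For $\fq\in\Omega_m$, we have
$\Theta(\bp,\fq)-\Theta(\bp^\flat,\fq)=\theta_\bp(\fq)-\theta_\bp(o_m)$.
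\end{lem}

\begin{proof}
By \eqref{eq:dy}, $\nu=y\cup a-c_\fq\cup\psi$ is a $2$-cocycle with values in
$\mu_{\ell^k}$. Its local invariants add to $0$, and those outside $S'$ vanish since
$\nu$ is unramified there.

On $D_v$ with $v\in S\cup\Sigma$, the cocycle $c_\fq$ is trivial by (P2). The places
in $\Sigma$ thus contribute $\Theta(\bp,\fq)-\Theta(\bp^\flat,\fq)$. The places in $S$
contribute $0$, since there $y$ is a coboundary at each vertex, by the construction in
Proposition \ref{prop:poly}.

For $v\in\cP$, the cochain $y-c_\fq\cup t_v$ is a cocycle in
$\hat T^1_\bp/\hat T^2_\bp$ by \eqref{eq:dy}, and so is a coboundary by Lemma
\ref{lem:adm}(a). Hence $\nu$ is locally cohomologous to $-c_\fq\cup\psi_v$. As
$\psi_v$ is unramified, the invariant depends only on the residue of $c_\fq$. These
places therefore contribute $\theta_\bp(o_m)-\theta_\bp(\fq)$.
\end{proof}

To describe $\theta_\bp$, make $A^D\times\hat T_\bp$ into a Heisenberg group by
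\[
(\chi,u)(\chi',u')=(\chi+\chi'-\beta(u,u'),\,u+u').
\]
The equation $d\psi=a\cup a$ says that $\sigma\mapsto(\psi(\sigma),a(\sigma))\sigma$
is a homomorphism to the semidirect product with $G_K$. Suppose $\sigma$ maps to
$z\in\Gamma$. Then $\sigma$ acts trivially on $A^D$ and $\sigma-1$ is invertible on
$\hat T_\bp$. So the image of $\sigma$ is conjugate under the Heisenberg group to
$(\chi_\bp(\sigma),0)\sigma$ for a unique $\chi_\bp(\sigma)$, namely
\[
\chi_\bp(\sigma)=\psi(\sigma)-\beta\bigl((\sigma-1)^{-1}a(\sigma),a(\sigma)\bigr).
\]
By uniqueness, $\chi_\bp$ is equivariant under conjugation, and in particular
invariant under conjugation by $G_L$. Unless $\fq$ and $o_m$ lie over the same
place, we have, up to a fixed sign,
\begin{equation}\label{eq:frob}
\theta_\bp(\fq)=\chi_\bp(\Fr_\fq)(x_m).
\end{equation}
Finally, for $\tau,\tau'\in G^\circ$, the commutator
$[\tau,\tau']=\tau\tau'\tau^{-1}\tau'^{-1}$ maps into $A^D$, and
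\begin{equation}\label{eq:comm}
\chi_\bp([\tau,\tau']\sigma)-\chi_\bp(\sigma)
=\beta(a(\tau'),a(\tau))-\beta(a(\tau),a(\tau')).
\end{equation}

\subsection{Cancellation}

Given tuples $\bp$ and $\bp'$, and $\varepsilon\in\{0,1\}^{m-1}$, let
$\bp^\varepsilon$ have $i$-th coordinate $\fp_i$ if $\varepsilon_i=0$ and $\fp_i'$
otherwise. Call $(\bp,\bp')$ {\em generic} if for each $i<m$, the place below $\fp_i$
differs from those below $\fp'_i$, $o_i$, and the $i$-th coordinates of all reference
tuples. By (P1), the nongeneric pairs have density at most $n^{O(1)}q^{-r^{1/4}}$.

\begin{lem}\label{lem:cancel}
For a generic pair,
\[
\E_{\fq\in\cP_m}\,\be\Bigl(\sum_\varepsilon(-1)^{|\varepsilon|}
\theta_{\bp^\varepsilon}(\fq)\Bigr)\ll\exp(r^{O(\kappa)})\,q^{-r^{1/4}/3}.
\]
\end{lem}

\begin{proof}
Put $\vartheta(\sigma)=\sum_\varepsilon(-1)^{|\varepsilon|}\chi_{\bp^\varepsilon}(\sigma)(x_m)$.
Since $|T|\le|R_k|^{2h}$, this function factors through a tame extension of degree
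$\exp(O(4^m(h+1)k))\le\exp(r^{O(\kappa)})$ with $n^{O(1)}$ geometric branch points.
By \eqref{eq:cheb} and \eqref{eq:frob}, it suffices to find an element of $G^\circ$
such that translation by it adds a nonzero constant to $\vartheta$.

By Lemma \ref{lem:B}, the expression
\[
B^+\bigl((x'_1-1)\cdots(x'_m-1)u,\ u'\bigr),\qquad x'_i\in A,\quad u,u'\in T,
\]
is not identically zero. It is a homomorphism in each $x'_i$ and is invariant under
the simultaneous action of $G$. Since the conjugates of $x_i$ generate $A$, it is
nonzero for some choice in which each $x_i'$ is conjugate to $x_i$ and $x'_m=x_m$.

Let $f=(\bp,o_m)$. For $i<m$, choose an inertia element $\iota_i\in G_K$ over the
place below $\fp_i$ with $\phi_f(\iota_i)=x'_i$. By Lemma \ref{lem:onto}, choose
$\tau_0,\tau'\in G^\circ$ with $a_f(\tau_0)=u$ and $a_f(\tau')=u'$. Set
\[
\tau=[\iota_1,[\iota_2,\dots[\iota_{m-1},\tau_0]\dots]]\in G^\circ.
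\]
For every $f'$ in the grid,
$a_{f'}(\tau)=\prod_{i<m}(\phi_{f'}(\iota_i)-1)\,a_{f'}(\tau_0)$. By genericity,
among all the vertices of all the modules $\hat T_{\bp^\varepsilon}$, the vertex $f$
occurs once, and every other vertex kills some $\iota_i$. So only $f$ contributes to
\eqref{eq:comm}. With $u''=\prod_{i<m}(x_i'-1)u$, translation by $[\tau,\tau']$
changes $\vartheta$ by
\[
B((x_m-1)u',u'')-B((x_m-1)u'',u')=-B^+((x_m-1)u'',u')\ne0.
\]
Here we used $(x_m-1)^*\equiv-(x_m-1)\pmod{\fa^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Split the average in \eqref{eq:goal} according to $\bp^\flat$ and the values of the
$X_J$ with $J\ne[m]$. There are at most $\exp(r^{O(\kappa)})$ possibilities. By
\eqref{eq:lower} and Lemma \ref{lem:recip}, each resulting term has the form
\[
\frac{|\cP_m|}{|\Omega_m|}\ \E_{\bp}\,\E_{\fq\in\cP_m}\,
\be(\theta_\bp(\fq))\prod_{i=1}^mb_i(\bp,\fq),
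\]
where $|b_i|\le1$ and $b_i$ is independent of the $i$-th coordinate. (The
indicator of $\Omega_m$ and the factor $\be(\Theta(\bp^\flat,\fq))$ go into $b_1$;
this uses $m\ge2$.) Applying Cauchy--Schwarz once in each coordinate removes the
$b_i$, and bounds the $2^m$-th power of the modulus of the average by
\[
\E_{\bp,\bp'}\Bigl|\E_{\fq\in\cP_m}\,
\be\Bigl(\sum_\varepsilon(-1)^{|\varepsilon|}\theta_{\bp^\varepsilon}(\fq)\Bigr)\Bigr|^2.
\]
By Lemma \ref{lem:cancel}, this is $O(q^{-r^{1/4}/4})$. The left side of
\eqref{eq:goal} is thus at most $\exp(r^{O(\kappa)}-r^{1/4-O(\kappa)})$ in modulus,
which is small enough for suitable $\kappa$.
\end{proof}

\section{Excess zeros}

It remains to show that an excess zero is an unlikely event for a
$\cU_2$-invariant random Lagrangian. Fix generators of $\fa^2$ as a
$\Z_\ell$-module. Call the matrices $yE_{ij}+y^*E_{ji}\in\Mat_h(R_k)$, with $y$ one
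of these generators, {\em elementary}. There are $O(h^2)$ of them, and since $\ell$
is odd they span the Hermitian matrices with entries in $\fa^2$.

\begin{lem}\label{lem:excess}
There is a constant $c_0$ with the following property. If $\exc(\phi_f)>0$, there
are $(u;0),(u';0)\in\Lambda_f$ and an elementary matrix $X$ with
$u^*Xu'\notin\ell^{c_0}R_k$.
\end{lem}

\begin{proof}
The finitely generated right $R$-module $Y=H^1(G_{S'},R_f)$ is torsion-free, since
$H^0(K,(R/\ell R)_f)=0$. For any $v$, the group $H^1(I_v,R_f)$ is torsion-free, as
$R$ is a summand of a permutation module for $I_v$. Frobenius has no fixed vectors on
it, because $\alpha$ has weight $1$. So the classes in $Y$ are everywhere unramified,
and $\loc$ embeds $Y/\ell^kY$ in $\Lambda_f\cap(R_k^h\oplus0)$.

Write $\bar R=R\otimes\bar\Q_\ell$, and let $\epsilon$ be a primitive idempotent in
the simple factor corresponding to $V$. The multiplicity of $\epsilon\bar R$ in
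$Y\otimes\bar\Q_\ell$ is $\dim H^1(G_{S'},V_f)$. By the Hochschild--Serre sequence and
weights, this is the dimension of the $\alpha$-eigenspace of $F$ on the cohomology
group defining the $L$-function. Frobenius is semisimple on the cohomology of a
smooth projective curve, so the multiplicity is $\ord(\phi_f)$. By Poincar\'e
duality, $\epsilon^*\bar R$ has the same multiplicity.

We claim that there are a saturated submodule $Y_0\subset Y$ of bounded rank, maps
$\pi,\pi'\in\Hom_R(Y_0,R)$, and $y\in\fa^2$, such that the form
\[
Q(u,u')=\pi(u)^*y\,\pi'(u')+\pi'(u)^*y^*\pi(u')
\]
is nonzero. By multilinearity, it is enough to find $\pi$, $\pi'$ and $y$ over
$\bar\Q_\ell$. There we may take $y$ to act as $1$ on the factors containing
$\epsilon$ and $\epsilon^*$, since $V^A=0$.

If $\rho$ is orthogonal and $\alpha^2=q$, choose $\epsilon=\epsilon^*$ and choose
$Y_0$ with $\epsilon\bar R$ a summand of $Y_0\otimes\bar\Q_\ell$. Taking $\pi=\pi'$ to
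be the projection gives $Q(\epsilon,\epsilon)=2\epsilon$. In every other case,
positive excess lets us choose $Y_0$ with $\epsilon^*\bar R\oplus\epsilon\bar R$ as a
summand. Indeed, either the two modules are not isomorphic, or $\rho$ is
symplectic, $\alpha^2=q$, and the multiplicity is at least $2$. Taking $\pi,\pi'$ to be the two
projections gives $Q((\epsilon^*,0),(0,\epsilon))=\epsilon$. This proves the claim.

By the Jordan--Zassenhaus theorem, $Y_0$ lies in one of finitely many isomorphism
classes. We may thus assume that $Q$ is nonzero modulo $\ell^{c_0}$ for a constant
$c_0\le k$. Now $Y_0/\ell^kY_0$ embeds in $R_k^h$, and $R_k$ is self-injective, so the
reductions of $\pi$ and $\pi'$ extend to $R_k^h$. Hence $Q$ reduces to $u^*Xu'$ for a
Hermitian matrix $X$ with entries in $\fa^2$. Expand $X$ in elementary matrices.
\end{proof}

\begin{lem}\label{lem:rare}
Let $\Lambda$ be a Lagrangian and $X$ an elementary matrix. The proportion of
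$g\in\cU_2$ such that $g\Lambda$ contains $(u;0)$ and $(u';0)$ with
$u^*Xu'\notin\ell^{c_0}R_k$ is $O(\ell^{-k})$.
\end{lem}

\begin{proof}
The maps $(w^+;w^-)\mapsto(w^+;w^--tXw^+)$, for $t\in\Z/\ell^k\Z$, form a subgroup of
$\cU_2$. As $\Lambda$ is arbitrary, it suffices to show that $O(1)$ values of $t$ have
the stated property. For such a $t$, the vectors $(u_t;tXu_t)$ and $(u'_t;tXu'_t)$
lie in $\Lambda$. For two such values $t,t'$, isotropy gives
\[
(t'-t)\,u_t^*Xu'_{t'}=0.
\]
The matrix $X$ involves at most two coordinates. Sort the values of $t$ into $O(1)$
classes by those coordinates of $u'_t$ modulo $\ell^{c_0}$. Within a class,
$u_t^*Xu'_{t'}\notin\ell^{c_0}R_k$, so $t\equiv t'\pmod{\ell^{k-c_0}}$.
\end{proof}

We now drop the assumptions on $r$ made in Section 3.

\begin{thm}\label{thm:main}
Let $G$ be a finite group, $A$ a minimal normal subgroup which is abelian of odd
prime exponent $\ell$, and $\rho$ an irreducible representation nontrivial on $A$.
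Let $q$ be prime to $|G|$, and let $\alpha$ be a $q$-Weil number of weight $1$
satisfying {\rm(H)}. Suppose that $q$ is good, as holds when it is large in terms of
$G$ and $[\Q(\alpha):\Q]$. Then there is $\delta>0$ such that for every nonempty
$\cH_\bn$ with $n$ branch points, $r$ of them with inertia in $A$,
\[
\E_{\phi\in\cH_\bn}\exc(\phi)\ll(\log n)^3(1+r)^{-\delta}.
\]
\end{thm}

\begin{proof}
We always have $\ord(\phi)\ll n$. If $S$ is the branch locus, the description of
$\ord(\phi)$ as a multiplicity also gives
$\ord(\phi)\le\dim H^1(G_S,R/\ell R)\ll s(\phi)+1$. By (G2), the covers with
$s(\phi)>C_0\log n$ contribute $O(1/n)$ to the average, and all others have excess
$O(\log n)$. Taking $\delta\le\kappa$, this proves the theorem when $r$ is bounded
or $r^\kappa<\log n$.

Otherwise, Theorem \ref{thm:equi} and Lemmas \ref{lem:excess} and \ref{lem:rare} show
that the covers of positive excess have density $O(h^2\ell^{-k}+1/r)$ in a prepared
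grid. By Lemma \ref{lem:prepare} and Proposition \ref{prop:free}, their density in
$\cH_\bn$ is
\[
O\bigl((\log n)^2\ell^{-k}+2^{-m_0}\log n+1/r\bigr).
\]
Both $\ell^k$ and $2^{m_0}$ are bounded below by a positive power of $r$.
\end{proof}

\begin{cor}\label{cor:all}
Under the same hypotheses, the average excess of all covers with at most $n$ geometric
branch points is $O(n^{-\delta'})$ for some $\delta'>0$.
\end{cor}

\begin{proof}
We may take $\delta<1$. The type of a cover is given by $b$ integers, one of which is a
lower bound for $r$. So the sum of $(1+r)^{-\delta}$ over the types with total $n'$ is
$O(n'^{\,b-1-\delta})$. Now apply (G1).
\end{proof}

Together with Lemma \ref{lem:H} and Proposition \ref{prop:large}, this gives the
result stated in the abstract.

\begin{cor}
Let $G$ have a nontrivial normal subgroup of odd order, and let $\rho$ be a faithful
irreducible representation. Let $q$ be a nonsquare, prime to $|G|$ and large in terms
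of $G$. Then all but a proportion $O(n^{-\delta'})$ of the geometrically connected
$G$-covers of $\P^1_{\F_q}$ with at most $n$ geometric branch points satisfy
\[
\ord_{s=1/2}L(s,\rho)=
\begin{cases}
1&\text{if $\rho$ is symplectic and the root number is $-1$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{cor}

\begin{rem}
For $G=S_3$ and $q$ as above, this says that $\zeta_M(1/2)\ne0$ for $100\%$ of the
cubic extensions $M/K$ with geometric Galois group $S_3$, ordered by the product of
the ramified primes.
\end{rem}

\section{Cyclic Pryms and elliptic surfaces}

\subsection{Applications}

We return to cyclic covers, where the Artin $L$-functions are those of id\`ele class
characters.

\begin{thm}
Let $N$ be an integer with an odd prime factor, and let $q$ be prime to $N$. Order the
geometrically connected $\Z/N\Z$-covers of $\P^1_{\F_q}$ by their number of branch points.
\begin{itemize}
\item[(a)] Suppose that $N$ is a prime power, $q$ is not a square, and either
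$N\mid q-1$ or $q$ is large in terms of $N$. Then for $100\%$ of the covers,
$L(1/2,\chi)\ne0$ for every faithful character $\chi$.
\item[(b)] Suppose that $N$ is not a prime power. The same holds for every $q$ which is
large in terms of $N$. Moreover, if $B/\F_q$ is an abelian variety and $q$ is large in
terms of $N$ and $\dim B$, then $100\%$ of the Pryms admit no nonzero
$\F_q$-homomorphism from $B$.
\end{itemize}
\end{thm}

\begin{proof}
Let $A$ be a subgroup of odd prime order, and apply Corollary \ref{cor:all}, using
Lemma \ref{lem:H} and Propositions \ref{prop:large} and \ref{prop:kummer}. For the last
claim, the Frobenius eigenvalues of the Prym are the inverse roots of the $L$-functions
of the faithful characters. Let $\alpha$ run over the Frobenius eigenvalues of $B$.
\end{proof}

\begin{rem}
If $N$ is an odd prime, then $r=n$ for every type. So for nonsquare
$q\equiv1\pmod N$, Theorem \ref{thm:main} also gives $100\%$ nonvanishing in the thin
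family of $N$-th power residue symbols of squarefree polynomials studied in \cite{DFL}.
\end{rem}

\begin{thm}
Fix any $q\equiv1\pmod6$. The elliptic curves over $K$ with $j=0$ and conductor of
degree at most $2n$ have average analytic rank, and hence average Mordell--Weil rank,
$O(n^{-\delta'})$ for some $\delta'>0$.
\end{thm}

\begin{proof}
These curves are the twists of $E_0:y^2=x^3+1$ by the characters $\chi:G_K\to\mu_6$,
and the conductor is twice the branch divisor of $\chi$. The Frobenius of $E_0$
commutes with $\mu_6$, so lies in $\Z[\zeta_6]$. If $\chi$ has geometric order $6$,
the analytic rank is the sum of the orders of vanishing of the $L$-functions of $\chi$
and $\bar\chi$ at $1/\alpha$ and $1/\bar\alpha$, for a Weil number
$\alpha\in\Z[\zeta_6]$ depending only on $q$. Take $\ell=3$. Then $e=2$, so $q$ is good
by Proposition \ref{prop:kummer}, and (H) holds by Lemma \ref{lem:H}. Corollary
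\ref{cor:all} thus applies to these $\gg n^4q^n$ curves. There are $O(nq^n)$ other
curves, each of analytic rank $O(n)$. Finally, by a theorem of Tate the Mordell--Weil
rank is at most the analytic rank.
\end{proof}

\subsection{Remaining cases}

For $j=0$, the number $r$ counts the fibers of types $\mathrm{IV}$ and
$\mathrm{IV}^*$. We may thus prescribe the number of fibers of each Kodaira type, as
long as $r$ exceeds a large power of $\log n$. We obtain nothing for surfaces with
only irreducible fibers, which is the family for which Rains computes the average
Selmer size. For the same reason, the ordering by height remains open.

The other restrictions enter at identifiable points. Hypothesis (H) supplies places
with no local cohomology, and it can fail when $q$ is a square. We use that $\ell$ is
odd in comparing orbits of $\cG_m$ and $\cU_m$, and in Lemmas \ref{lem:B} and
\ref{lem:excess}. In particular, we do not treat $j=1728$ or recover the quadratic
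theorems of \cite{KPS,Shen}. If $G$ has no nontrivial abelian normal subgroup, there
are no grids at all. The lower bound on $q$, on the other hand, is used only to
verify (G1) and (G2).

\end{document}
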